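\documentclass[aps,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\artanh}{\operatorname{artanh}}

\begin{document}

\title{Exact solution of the spin-$1/2$ Ising ferromagnet on the Bethe lattice
in arbitrary magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve the spin-$1/2$ Ising model on the Bethe lattice with non-negative
couplings and site-dependent fields of either sign, at every temperature. An
equation of motion for the entropy shows that, on any graph with $N$ sites and
no loop shorter than $g$, the partition function exceeds its Bethe approximation
by a factor of at most $e^{6N/g}$. The constant is independent of the couplings,
the fields and the coordination numbers, and the order $N/g$ is optimal. We
deduce that the free energy has a thermodynamic limit on sparse graphs
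converging locally to a tree, and that a variational principle on the tree gives
its value. For independent random fields this proves the cavity formula and
identifies the physical solution of the self-consistent equation. Correlation
functions of every order are obtained for all but countably many values of the
uniform part of the field. The free energy of the ferromagnetic Potts model on
non-regular tree-like graphs also follows.
\end{abstract}

\maketitle

\section{Introduction}

Mancini and Naddeo \cite{MN} used equations of motion to solve the Ising
ferromagnet on the Bethe lattice of coordination number $z$, with a uniform
coupling and a uniform field. They reduced the problem to one parameter, fixed
by a polynomial equation, and expressed through it the thermodynamics and the
correlation functions up to four points. Their results agree with, and extend,
those found by recursion and transfer matrices \cite{baxter,HI}. The derivation
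needs all sites to be equivalent, and the physical root is chosen by inspecting
the finitely many candidates. When the field changes from site to site, there is
one unknown for each directed bond. For random fields the polynomial is replaced
by an equation for a probability distribution \cite{bruinsma}, which may have
several solutions. One then has to prove that some solution describes
equilibrium, and to say which.

A finite fraction of the sites of a Cayley tree lies on its boundary. Equilibrium
on the Bethe lattice is therefore defined through large finite graphs that look
like the tree around a typical site, such as random regular graphs \cite{MP}.
Dembo and Montanari \cite{DM} proved that the Bethe--Peierls free energy is
exact for the ferromagnet on such graphs. More general trees were treated in
Ref.~\cite{DMS}, and the limiting Gibbs states in Refs.~\cite{MMS,BD}. These
proofs use correlation inequalities that require all fields to have the same
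sign.

Less is known for fields of both signs. Ruozzi \cite{ruozzi} proved that the
Bethe partition function $Z_B$ is a lower bound on the true one. Can and van der
Hofstad \cite{CH} reduced the Potts model on non-regular graphs to this
mixed-sign problem, and computed the limit in regimes where the signs agree.
Montanari and Ren \cite{MR} allow arbitrary bounded fields, under a spectral
condition which amounts to high temperature. It is also known that the
random-field ferromagnet has no spin-glass phase \cite{KRZ,chatterjee}, and that
on random graphs replica symmetry leads to the Bethe equations for the cavity
fields of the finite sample \cite{CP}. These last results do not select a
solution of the equations.

In this paper we remove the restrictions on the signs of the fields and on the
temperature. Section II defines the model. In Section III we prove that
$Z\le e^{6N/g}Z_B$ on every graph with $N$ sites and no loop shorter than $g$.
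In Section IV we obtain the thermodynamic limit, together with the variational
principle which fixes the unknown parameters. Sections V and VI give the local
magnetizations and the correlation functions of any order. In Section VII we
apply the solution to random fields, to a uniform field and to the Potts model.
Conclusions and five technical Appendices close the paper.

Our equations of motion differ from those of Ref.~\cite{MN}: they describe how
the Gibbs state changes while the spins are observed through noise. This is
Eldan's stochastic localization \cite{eldan1,EM}, which he used to control the
mean-field approximation \cite{eldan2}. The new point is that, along this flow,
the error of the Bethe entropy is governed by the number of loops in the level
sets of the two-point function. A bound of order $N/g$, with the sharp constant,
was recently proved for the permanent by Dong and Jain \cite{DJ}. They also
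follow the Bethe entropy under conditioning, but use its concavity for perfect
matchings, a property which fails for the Ising model.

\section{The model}

Let $G$ be a finite simple graph with a set $V$ of $N$ sites and a set $E$ of
bonds. The spins take the values $S_i=\pm1$ and the Hamiltonian $\mathcal H$ is
given by
\begin{equation}
-\beta\mathcal H=\sum_{ij\in E}K_{ij}S_iS_j+\sum_{i\in V}b_iS_i,
\qquad K_{ij}=\beta J_{ij}\ge0,\quad b_i=\beta h_i\in\mathbb R .
\label{ham}
\end{equation}
We write $Z$ for the partition function, $\mu$ for the Gibbs measure and
$m_i=\langle S_i\rangle$. For any fields, increasing functions of the spins have
non-negative covariance. Moreover, if the fields are raised, the old and new
measures can be coupled so that no spin decreases \cite{FKG}. We refer to these
two facts as the FKG inequalities.

Let $H$ denote the Shannon entropy, and $s(x)$ the entropy of one spin of mean
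$x$. For a bond we define
\begin{equation}
\psi_K(x,y)=\max_\tau\big\{K\langle\sigma\sigma'\rangle_\tau+H(\tau)\big\}
-s(x)-s(y),
\label{psi}
\end{equation}
where $\tau$ runs over the laws of two spins with means $x$ and $y$. As shown in
Appendix A, the maximizer is
$\tau(\sigma,\sigma')=\frac14[(1+x\sigma)(1+y\sigma')+\Gamma\sigma\sigma']$,
with covariance
\begin{equation}
\Gamma_K(x,y)=\frac{A(1-x^2)(1-y^2)}{c+\sqrt{c^2-A^2(1-x^2)(1-y^2)}},
\qquad A=e^{4K}-1,\quad c=2+A(1-xy).
\label{gamma}
\end{equation}
For $|x|,|y|<1$ it is the only law with means $x,y$ of the form
\begin{equation}
\tau(\sigma,\sigma')\propto e^{K\sigma\sigma'+\eta\sigma+\eta'\sigma'} .
\label{tau}
\end{equation}
The function $\psi$ is continuous, satisfies $|\psi_K|\le K$, and is
supermodular: $\partial_x\partial_y\psi_K\ge0$. The Bethe partition function is
\begin{equation}
\ln Z_B=\max_{x\in[-1,1]^V}\Phi_G(x),\qquad
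\Phi_G(x)=\sum_i\big[b_ix_i+s(x_i)\big]+\sum_{ij\in E}\psi_{K_{ij}}(x_i,x_j).
\label{ZB}
\end{equation}
Ruozzi's theorem \cite{ruozzi}, valid for binary models with log-supermodular
weights, states that for every Hamiltonian (\ref{ham})
\begin{equation}
Z\ge Z_B .
\label{ruo}
\end{equation}

Let us now specify the thermodynamic limit. We regard $b_i$ and $K_{ij}$ as
marks on the graph. Two rooted marked graphs are close if large balls around
their roots are isomorphic, with nearly equal marks. The connected, locally
finite ones, taken up to isomorphism, form a Polish space \cite{AL}. Put
\begin{equation}
\gamma_i=|b_i|+\sum_{j\sim i}(1+K_{ij}),
\end{equation}
where $j\sim i$ runs over the neighbors of $i$. We call a sequence $G_N$, with
$N\to\infty$, \emph{tree-like} if:
\begin{itemize}
\item[(i)] $G_N$, rooted at a uniformly chosen site $o$, converges in law to a
random rooted marked tree $(\T,o)$;
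\item[(ii)] $N^{-1}\sum_i\gamma_i\to\E\gamma_o<\infty$.
\end{itemize}
The Bethe lattice is the case in which every site of $\T$ has $z$ neighbors.
Condition (ii) makes $\gamma_o$ uniformly integrable. Hence the site average of
any continuous function bounded by a multiple of $1+\gamma_o$ converges to its
expectation on $\T$. If $G_N$ is random and (i), (ii) hold in probability, our
conclusions hold in probability, as one sees by passing to almost surely
convergent subsequences.

Every such limit, also when it carries further marks, is unimodular \cite{AL}.
This means that
\begin{equation}
\E\sum_{j\sim o}F(\T,o,j)=\E\sum_{j\sim o}F(\T,j,o)
\label{mtp}
\end{equation}
for non-negative or integrable $F$. It implies that a property holding almost
surely at the root holds almost surely at all sites.

\section{Equations of motion for the entropy}

In this Section $G$ is any finite graph with no loop (cycle) shorter than $g$.
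We put $r=\lfloor g/2\rfloor$ and assume at first that $r\ge4$.

Draw a configuration $S^*$ from $\mu$ and observe $Y_i(t)=tS_i^*+B_i(t)$, where
the $B_i$ are independent Brownian motions. By Bayes' rule, the law $\mu_t$ of
$S^*$ given the observations up to time $t$ is the Gibbs measure with the same
couplings and with fields $b_i+Y_i(t)$. Any function $O$ of the spins obeys the
equation of motion \cite{eldan1,EM}
\begin{equation}
d\langle O\rangle_t=\sum_k\Cov_t(O,S_k)\,dW_k ,
\label{eom}
\end{equation}
where the $W_k(t)=Y_k(t)-\int_0^t\langle S_k\rangle_{t'}dt'$ are independent
Brownian motions. In this Section $\E$ averages over $S^*$ and the noise. We
have $\E\langle O\rangle_t=\langle O\rangle$, and $\mu_t$ concentrates on $S^*$
as $t\to\infty$. Leaving the time implicit, we write
\begin{equation}
C_{ik}=\Cov_t(S_i,S_k),\qquad v_i=C_{ii}>0,\qquad a_{ik}=C_{ik}^2/v_i .
\end{equation}
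The FKG inequalities give $C_{ik}\ge0$, and the Cauchy--Schwarz inequality gives
$a_{ik}\le a_{kk}=v_k$.

For $U\subseteq V$, let $H_t(U)$ be the entropy of the spins $S_U$ under
$\mu_t$. We apply Eq.~(\ref{eom}) to the indicator $\mathbf 1_\sigma$ of each
configuration $\sigma$ of $U$. It\^o's formula, whose martingale term has
bounded coefficients, yields
\begin{equation}
\frac{d}{dt}\E H_t(U)=-\frac12\,\E\sum_k\mathcal V_k(U),\qquad
\mathcal V_k(U)=\sum_\sigma
\frac{\Cov_t(\mathbf 1_\sigma,S_k)^2}{\langle\mathbf 1_\sigma\rangle_t}.
\label{eomH}
\end{equation}
The quantity $\mathcal V_k(U)$ is the variance of the conditional mean of $S_k$
given $S_U$. It therefore increases with $U$, and
\begin{equation}
\mathcal V_k(V)=a_{kk},\qquad \mathcal V_k(\{i\})=a_{ik},\qquad
\mathcal V_k(\{i,j\})\ge\max(a_{ik},a_{jk}).
\label{Vk}
\end{equation}

Let us consider the difference between the true entropy and the Bethe entropy,
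\begin{equation}
D_t=H_t(V)-\sum_iH_t(\{i\})
+\sum_{ij\in E}\big[H_t(\{i\})+H_t(\{j\})-H_t(\{i,j\})\big].
\end{equation}
Since $\E D_t\to0$ as $t\to\infty$, Eqs.~(\ref{eomH}) and (\ref{Vk}) give, for
any $\epsilon>0$,
\begin{equation}
\E D_\epsilon\le\frac12\,\E\int_\epsilon^\infty\sum_kL_k\,dt,\qquad
L_k=a_{kk}-\sum_ia_{ik}+\sum_{ij\in E}\min(a_{ik},a_{jk}).
\label{Deps}
\end{equation}
To interpret $L_k$, introduce the level sets $U_\lambda=\{i:a_{ik}>\lambda\}$,
and let $e(U)$ be the number of bonds with both ends in $U$. Then
\begin{equation}
L_k=\int_0^{a_{kk}}\big[e(U_\lambda)-|U_\lambda|+1\big]\,d\lambda .
\label{layer}
\end{equation}
For a connected set the bracket is the number of independent loops. In Appendix
B we show that every non-empty $U$ satisfies
\begin{equation}
e(U)-|U|+1\le\big(2|U|/r\big)^{4/3}.
\label{loops}
\end{equation}
As a function of $\lambda$, $|U_\lambda|$ is the sum of the indicators of the
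intervals $[0,a_{ik})$. Minkowski's inequality in $L^{4/3}$ thus gives
$\int|U_\lambda|^{4/3}d\lambda\le(\sum_ia_{ik}^{3/4})^{4/3}$. We now use
$C_{ik}\ge0$ to write $a_{ik}^{3/4}=C_{ik}^{1/2}\cdot C_{ik}v_i^{-3/4}$, and
apply the Cauchy--Schwarz inequality:
\begin{equation}
L_k\le\Big(\frac2r\Big)^{4/3}\chi_k^{2/3}Q_k^{2/3},\qquad
\chi_k=\sum_iC_{ik},\qquad Q_k=\sum_i\frac{C_{ik}^2}{v_i^{3/2}} .
\label{Lk}
\end{equation}

Both factors are controlled by the equation of motion. For the total
magnetization $M=\sum_iS_i$, Eq.~(\ref{eom}) reads
$d\langle M\rangle_t=\sum_k\chi_k\,dW_k$, and $\langle M\rangle_t$ tends to
$M^*=\sum_iS_i^*$. The conditional mean is the best estimator in mean square, so
that
\begin{equation}
\E\int_\epsilon^\infty\sum_k\chi_k^2\,dt
=\E\big(M^*-\langle M\rangle_\epsilon\big)^2
\le\E\Big(M^*-\frac1\epsilon\sum_iY_i(\epsilon)\Big)^2=\frac N\epsilon .
\label{sum1}
\end{equation}
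Next we apply It\^o's formula to $\sqrt{v_i}=(1-\langle S_i\rangle_t^2)^{1/2}$.
The martingale term has bounded coefficients because $C_{ik}\le\sqrt{v_i}$, and
we find $\frac{d}{dt}\E\sqrt{v_i}=-\frac12\E\sum_kC_{ik}^2v_i^{-3/2}$. Since
$0\le v_i\le1$, integration and summation over $i$ give
\begin{equation}
\E\int_\epsilon^\infty\sum_kQ_k\,dt\le2N .
\label{sum2}
\end{equation}
By H\"older's inequality, Eqs.~(\ref{Deps}) and (\ref{Lk})--(\ref{sum2}) imply
\begin{equation}
\E D_\epsilon\le\frac12\Big(\frac2r\Big)^{4/3}
\Big(\frac N\epsilon\Big)^{1/3}(2N)^{2/3}=\frac{2N}{r^{4/3}\epsilon^{1/3}} .
\label{Dbound}
\end{equation}

It remains to go back to $t=0$, where
$\ln Z=H_0(V)-\beta\langle\mathcal H\rangle$. Equation (\ref{eomH}) gives
$H_0(V)\le\E H_\epsilon(V)+N\epsilon/2$, while the mean of the original
Hamiltonian is conserved. Furthermore, by Eqs.~(\ref{psi}) and (\ref{ZB}),
\begin{equation}
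H_\epsilon(V)-D_\epsilon-\beta\langle\mathcal H\rangle_\epsilon
\le\Phi_G\big(\langle S\rangle_\epsilon\big)\le\ln Z_B .
\end{equation}
Hence $\ln Z\le\ln Z_B+N\epsilon/2+\E D_\epsilon$. With $\epsilon=1/r$ the error
is at most $5N/(2r)\le5N/(g-1)\le6N/g$.

If $g\le7$, we use instead that $s(\pm1)=0$ and $\psi_K(\pm1,y)=\pm Ky$. Thus
$\Phi_G=-\beta\mathcal H$ on spin configurations, so $Z\le2^NZ_B$, and
$\ln2<6/7$. Recalling Eq.~(\ref{ruo}), we have in all cases
\begin{equation}
\boxed{\;0\le\ln Z-\ln Z_B\le\frac{6N}{g}\;}
\label{main}
\end{equation}
for arbitrary fields, non-negative couplings and coordination numbers. The rest
of the paper is built on this inequality.

The order $N/g$ cannot be improved. On a ring of $g$ sites with coupling $K$ and
no field, $Z=(2\cosh K)^g(1+\tanh^gK)$. There $\Phi_G$ is a sum of $g$ terms
$K\langle\sigma\sigma'\rangle+H(\sigma'|\sigma)$, each at most $\ln(2\cosh K)$.
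Disjoint rings with $K\to\infty$ show that the constant $6$ cannot be replaced
by any number below $\ln2$.

A few short loops are harmless. Let $G$ now be arbitrary, and let $n_g$ of its
sites lie on loops shorter than $g$. Freezing these spins in their most probable
configuration lowers $\ln Z$ by at most $n_g\ln2$. Up to a constant, what
remains is a model (\ref{ham}) with shifted fields, to which Eq.~(\ref{main})
applies. Its Bethe functional, with the same constant, is $\Phi_G$ with the
frozen $x_i$ set to $\pm1$. Therefore
\begin{equation}
0\le\ln Z-\ln Z_B\le\frac{6N}{g}+n_g\ln2 .
\label{main2}
\end{equation}

\section{Self-consistency and the thermodynamic limit}

From now on $G_N$ is a tree-like sequence. Then $n_g=o(N)$ for each $g$, and
Eq.~(\ref{main2}) gives $\ln Z=\ln Z_B+o(N)$. The maximizer in Eq.~(\ref{ZB})
could still depend on the global structure of $G_N$. We now show that the limit
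of the maximum depends only on $\T$.

By an \emph{invariant profile} we mean random marks $x_i\in[-1,1]$ on $\T$ such
that Eq.~(\ref{mtp}) holds for $(\T,x)$. For such a profile we define
\begin{equation}
\Phi[x]=\E\Big[b_ox_o+s(x_o)+\frac12\sum_{j\sim o}\psi_{K_{oj}}(x_o,x_j)\Big].
\label{Phi}
\end{equation}
Any measurable function $f$ of rooted marked trees, with values in $[-1,1]$,
gives an invariant profile $x_i=f(\T,i)$ with no additional randomness. We put
\begin{equation}
\phi=\sup_f\Phi[f].
\label{phi}
\end{equation}
The functional $\Phi[f]$ is continuous in $L^1$. Indeed, almost sure convergence
at the root implies convergence at its neighbors, and the integrand is bounded
by $\gamma_o+\ln2$. Thus the supremum may be restricted to functions $f$ that
are defined and continuous on all rooted marked graphs.

Additional randomness cannot raise $\Phi$. To see this we use the rearrangement
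inequality \cite{tchen}: if $\psi$ is continuous and supermodular, and $X,X'$
are bounded random variables with quantile functions $q,q'$, then
\begin{equation}
\E\,\psi(X,X')\le\int_0^1\psi\big(q(u),q'(u)\big)\,du .
\label{rearr}
\end{equation}
Given an invariant profile, let $\pi(\T,o)$ be the conditional law of $x_o$
given $(\T,o)$, and let $f_u(\T,o)$ be its $u$-quantile. Give to $(\T,o,j,x)$
the finite measure $\E\sum_{j\sim o}$. Under this measure the conditional law of
$x_o$ given $(\T,o,j)$ is still $\pi(\T,o)$, because $\sum_jF(\T,o,j)$ is a
function of $(\T,o)$ for every test function $F$. By Eq.~(\ref{mtp}), the
conditional law of $x_j$ is $\pi(\T,j)$. We apply Eq.~(\ref{rearr})
conditionally to the bond term of Eq.~(\ref{Phi}). The site term is the average
over $u$ of the site terms of $f_u$. Hence
\begin{equation}
\Phi[x]\le\int_0^1\Phi[f_u]\,du\le\phi .
\label{inv}
\end{equation}

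Now mark $G_N$ with a maximizer of $\Phi_{G_N}$. The new marks are bounded, so
every subsequence has a further subsequence converging locally to an invariant
profile $x$. Along it $N^{-1}\ln Z_B\to\Phi[x]\le\phi$. Conversely, for
continuous $f$ the trial values $x_i=f(G_N,i)$ give
$N^{-1}\Phi_{G_N}(x)\to\Phi[f]$, so that $\liminf N^{-1}\ln Z_B\ge\phi$. We
conclude that, for every tree-like sequence,
\begin{equation}
\boxed{\;\lim_{N\to\infty}\frac1N\ln Z=\phi\;}
\label{limit}
\end{equation}
and the free energy per site is $-\phi/\beta$.

\section{Local magnetizations}

Let $\phi(\alpha)$ be the limit (\ref{limit}) when every $b_i$ is replaced by
$b_i+\alpha$. This function is convex, hence differentiable outside a countable
set. We say that the model is at a \emph{regular point} if $\phi(\alpha)$ is
differentiable at $\alpha=0$, that is, if the mean magnetization does not jump
there. This is assumed in the present Section and in the next. For $\delta>0$
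define
\begin{equation}
\Delta_N(\delta)=\frac1N\sum_i\big[m_i(b+\delta)-m_i(b-\delta)\big],\qquad
\Delta(\delta)=\limsup_{N\to\infty}\Delta_N(\delta).
\end{equation}
The convergence of the convex functions $N^{-1}\ln Z(b+\alpha)$ implies that
$\Delta(\delta)\to0$ as $\delta\to0$.

Take any $x\in[-1,1]^V$ and put $\xi_i=\operatorname{sign}(x_i-m_i)$. For the
fields $b+\delta\xi$, Eq.~(\ref{ruo}) and the convexity of $\ln Z$ give
\begin{equation}
\Phi_{G_N}(x)+\delta\sum_i\xi_ix_i\le\ln Z(b+\delta\xi)
\le\ln Z(b)+\delta\sum_i\xi_im_i(b+\delta\xi).
\end{equation}
By the FKG inequalities, both $m_i(b+\delta\xi)$ and $m_i=m_i(b)$ lie between
$m_i(b-\delta)$ and $m_i(b+\delta)$. Therefore
\begin{equation}
\frac1N\sum_i|x_i-m_i|\le\Delta_N(\delta)+\frac{\ln Z-\Phi_{G_N}(x)}{N\delta}.
\label{stab}
\end{equation}

Let $f_n$ be continuous functions with $\Phi[f_n]\to\phi$, and put
$\ell_n=\limsup_NN^{-1}\sum_i|f_n(G_N,i)-m_i|$. Equations (\ref{limit}) and
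(\ref{stab}) give $\ell_n\le\Delta(\delta)+(\phi-\Phi[f_n])/\delta$ for every
$\delta$, so $\ell_n\to0$. Since $\E|f_n-f_{n'}|\le\ell_n+\ell_{n'}$, the
sequence converges in $L^1$ to a function $f^*$ with $\Phi[f^*]=\phi$. Any other
maximizer is also the limit of such a sequence, and interlacing the two
sequences shows that it equals $f^*$ almost surely.

Thus the variational problem (\ref{phi}) has a unique solution. Since
$\ell_n\to0$, the graph $G_N$ marked with its true magnetizations converges
locally to $\T$ marked with
\begin{equation}
m_i=f^*(\T,i).
\label{mag}
\end{equation}

\section{Non local correlation functions}

For a finite tree $\Lambda$ with couplings $K_{ij}$, and for
$x\in(-1,1)^\Lambda$, define
\begin{equation}
\nu_\Lambda[x](S)=\prod_{i\in\Lambda}\frac{1+x_iS_i}{2}
\prod_{ij\in E(\Lambda)}
\left[1+\frac{\Gamma_{K_{ij}}(x_i,x_j)\,S_iS_j}{(1+x_iS_i)(1+x_jS_j)}\right].
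\label{nu}
\end{equation}
This is the Markov chain on $\Lambda$ whose bond laws are the maximizers in
Eq.~(\ref{psi}). Let $\Lambda$ be a ball of fixed radius around a uniformly
chosen site of $G_N$, and let $\mu_\Lambda$ be the marginal of $\mu$ on it. In
Appendix C we prove that, at a regular point,
\begin{equation}
\big\|\mu_\Lambda-\nu_\Lambda[m]\big\|_{\rm TV}\to0\quad\text{in probability},
\label{TV}
\end{equation}
where the norm is the total variation. Together with Eq.~(\ref{mag}), this shows
that the rooted marked graph and $\mu_\Lambda$ converge jointly in law to
$(\T,o)$ and $\nu_\Lambda[f^*]$.

All correlation functions of the limiting state now follow by expanding the
second product in Eq.~(\ref{nu}), as is usual for binary Markov chains on trees
(compare Ref.~\cite{ZS}). Let $U$ be any finite set of sites of $\T$, let
$\Lambda$ be the smallest subtree containing it, and put
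$\Gamma_{ij}=\Gamma_{K_{ij}}(m_i,m_j)$. Summing over each spin separately, we
obtain
\begin{equation}
\boxed{\;\Big\langle\prod_{i\in U}S_i\Big\rangle
=\sum_{F\subseteq E(\Lambda)}\ \prod_{ij\in F}\Gamma_{ij}\prod_{i\in\Lambda}
\frac{(1+m_i)^{1-d_i}+(-1)^{d_i+u_i}(1-m_i)^{1-d_i}}{2}\;}
\label{npoint}
\end{equation}
Here $d_i$ is the number of bonds of $F$ at $i$, and $u_i$ equals $1$ for
$i\in U$ and $0$ otherwise. In particular, by condition (ii), the internal
energy per site tends to
$-\E[h_om_o+\frac12\sum_{j\sim o}J_{oj}(m_om_j+\Gamma_{oj})]$.

Let us write the law of the bond $ij$ in the form (\ref{tau}), with cavity
fields $\eta_{i\to j}$ acting on $S_i$ and $\eta_{j\to i}$ acting on $S_j$. Put
$\theta(K,\eta)=\artanh(\tanh K\tanh\eta)$, so that $|\theta|\le K$ and
$\cosh(K\sigma+\eta)\propto e^{\sigma\theta(K,\eta)}$ for $\sigma=\pm1$. Summing
over $S_j$ gives $\artanh m_i=\eta_{i\to j}+\theta(K_{ij},\eta_{j\to i})$. In
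the Markov chain (\ref{nu}), the spin $S_i$ conditioned on its neighbors feels
the field
\[
\artanh m_i-\sum_{k\sim i}\theta(K_{ik},\eta_{k\to i})+\sum_{k\sim i}K_{ik}S_k .
\]
In $G_N$, and hence in the limit, it feels the field $b_i+\sum_kK_{ik}S_k$.
Comparing the two expressions, we find
\begin{equation}
\eta_{i\to j}=b_i+\sum_{k\sim i,\ k\ne j}\theta(K_{ik},\eta_{k\to i}).
\label{cav}
\end{equation}
The equilibrium state therefore solves the Bethe--Peierls equations, and
Eq.~(\ref{phi}) singles it out among their solutions.

\section{Results}

\subsection{Random magnetic field}

Let $G_N$ be any $z$-regular graphs, $z\ge2$, with $n_g=o(N)$ for every $g$. Let
the $b_i$ be identically distributed with $\E|b|<\infty$, and the $K_{ij}\ge0$
identically distributed with $\E K<\infty$, all being independent of each other
and of the graph. By the law of large numbers, conditions (i) and (ii) hold in
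probability, and $\T$ is the Bethe lattice with independent disorder.

We call a probability law $\rho$ on the real line \emph{self-consistent} if
\begin{equation}
b+\sum_{k=1}^{z-1}\theta(K_k,\eta_k)\quad\text{has law }\rho ,
\label{rde}
\end{equation}
where the $\eta_k$ have law $\rho$ and all variables are independent. With the
same convention, the cavity functional \cite{MP} is
\begin{align}
\mathcal P(\rho)={}&\E\ln\sum_{\sigma=\pm1}e^{b\sigma}\prod_{k=1}^z
\frac{\cosh(K_k\sigma+\eta_k)}{\cosh\eta_k}\nonumber\\
&-\frac z2\,\E\ln\big(\cosh K+\sinh K\tanh\eta_1\tanh\eta_2\big).
\label{P}
\end{align}
In Appendix D we associate with every self-consistent $\rho$ an invariant
profile $x$ such that $\Phi[x]=\mathcal P(\rho)$. By Eq.~(\ref{inv}),
$\mathcal P(\rho)\le\phi$.

Suppose that the model is at a regular point. In Appendix E we show that the
equilibrium field $\eta_{i\to j}$ depends only on the disorder in the branch
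that contains $i$ after the bond $ij$ is removed. The fields entering a finite
subtree are then independent of each other and of the disorder on and next to
it. By symmetry they have a common law $\rho^*$. By Eq.~(\ref{cav}) this law is
self-consistent and its profile is $f^*$, so $\mathcal P(\rho^*)=\phi$.

No other self-consistent law attains this value. Indeed, if
$\mathcal P(\rho)=\phi$, then Eq.~(\ref{inv}) and the uniqueness of $f^*$ force
$f_u=f^*$ for almost all $u$. Hence $x=f^*$. Since $x$ and the couplings
determine the cavity fields, $\rho=\rho^*$.

If the point is not regular, choose regular shifts $\alpha_n\to0$. The
corresponding laws $\rho_n^*$ are tight, because $|\theta|\le K$. Any weak limit
$\rho$ is self-consistent, and dominated convergence gives
$\mathcal P(\rho)=\lim\phi(\alpha_n)=\phi$. We have thus proved that, at every
temperature and for all the disorder distributions considered,
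\begin{equation}
\boxed{\;\frac1N\ln Z\longrightarrow
\max\big\{\mathcal P(\rho):\rho\text{ satisfies Eq.~(\ref{rde})}\big\}\;}
\label{rfim}
\end{equation}
in probability. At regular points the maximizer is unique. The correlation
functions are then given by Eq.~(\ref{npoint}), with
$m_i=\tanh[b_i+\sum_k\theta(K_{ik},\eta_{k\to i})]$. The fields entering
$\Lambda$ are drawn independently from $\rho^*$, and those inside it are
computed from Eq.~(\ref{cav}).

\subsection{Uniform magnetic field}

For constant $b$ and $K$ there is no disorder, so at a regular point $\rho^*$ is
concentrated on one value $\eta=b+(z-1)\theta(K,\eta)$. Define $X$ by
$X/(1-X)=e^{2(\eta-K)}$. Then $1+AX=e^{2K+2\theta(K,\eta)}$, and the equation for
$\eta$ becomes
\begin{equation}
X=(1-X)\,e^{2(b-zK)}(1+AX)^{z-1},
\end{equation}
which is the self-consistent equation of Ref.~\cite{MN}. Put
$p=\Gamma/(1-m^2)$. For sites at positions $0<j<l$ along a path,
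Eq.~(\ref{npoint}) gives
\begin{equation}
\langle S_0S_j\rangle=m^2+(1-m^2)p^j,\qquad
\langle S_0S_jS_l\rangle=m^3+m(1-m^2)\big(p^j+p^{l-j}-p^l\big),
\end{equation}
as found there. At $b=0$ below the critical temperature, the limiting state is a
mixture of two Markov chains \cite{MMS}. The restriction to regular points in
Section VI therefore cannot be dropped.

\subsection{The Potts model}

For $q\ge2$, $w\ge0$ and $B\ge0$, consider the random-cluster partition function
\begin{equation}
Z_{\rm RC}=\sum_{F\subseteq E}w^{|F|}\prod_{\mathcal C}
\big[1+(q-1)e^{-B|\mathcal C|}\big],
\end{equation}
where $\mathcal C$ runs over the components of $(V,F)$. For integer $q$,
$e^{BN}Z_{\rm RC}$ is the partition function of the Potts ferromagnet with
coupling $\ln(1+w)$ and field $B$. Let $Z$ refer to the Ising model with
\begin{equation}
K=\frac14\ln\Big[(1+w)\Big(1+\frac{w}{q-1}\Big)\Big],\qquad
b_i=\frac{z_i}{4}\ln\frac{1+w}{1+w/(q-1)}+\frac{B-\ln(q-1)}{2},
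\label{potts}
\end{equation}
where $z_i$ is the coordination number of $i$. Can and van der Hofstad
\cite{CH}, extending Ref.~\cite{BBC}, proved that
\begin{equation}
1\le\frac{Z_{\rm RC}}{e^{K|E|}\,[(q-1)e^{-B}]^{N/2}\,Z}\le q^{\mathcal L}.
\end{equation}
Here $\mathcal L$ is the largest possible number of components of $(V,F)$ that
contain a loop, so that $\mathcal L\le N/g+n_g$.

On a non-regular graph the fields (\ref{potts}) may have both signs, which is no
longer an obstacle. Let $G_N$ converge locally to a tree, with mean coordination
number tending to $\E z_o<\infty$. With the marks (\ref{potts}) the sequence is
tree-like, and Eq.~(\ref{limit}) gives
\begin{equation}
\lim_{N\to\infty}\frac1N\ln Z_{\rm RC}
=\frac K2\,\E z_o+\frac{\ln(q-1)-B}{2}+\phi .
\end{equation}
Thus the Bethe lower bound of Ref.~\cite{CH} is asymptotically exact for all
these parameters, for example on sparse Erd\H{o}s--R\'enyi graphs. To our
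knowledge, for $q>2$ the whole temperature range had been covered only when the
limiting tree is regular \cite{DMSS,BBC,CH,BBC2}.

\section{Conclusions}

We have shown that, for an Ising ferromagnet in arbitrary fields, the Bethe
approximation to $N^{-1}\ln Z$ is accurate to $6/g$ when no loop is shorter than
$g$. On tree-like graphs this gives the free energy at all temperatures and,
away from jumps of the magnetization, all correlation functions. For independent
disorder on the Bethe lattice, the physical solution of the self-consistent
equation is the one that maximizes $\mathcal P$. We have not solved that
equation in closed form, nor determined the weights of the coexisting phases at
a jump. The best constant in Eq.~(\ref{main}) lies between $\ln2$ and $6$, and
its value remains open.

\appendix

\section{Calculation of $\psi_K$}

The facts collected here are known \cite{WT,WJ}. If $|x|=1$ or $|y|=1$, the
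product law is the only admissible one. Let $|x|,|y|<1$, and put $v=1-x^2$,
$v'=1-y^2$. The admissible laws are parametrized by their covariance $\Gamma$.
The entropy is strictly concave in $\Gamma$, with infinite slope at the ends of
the allowed interval. The maximizer is therefore the unique stationary point,
given by $\tau_{++}\tau_{--}=e^{4K}\tau_{+-}\tau_{-+}$. This condition is
equivalent to Eq.~(\ref{tau}), and also to
\begin{equation}
A\Gamma^2-2c\,\Gamma+Avv'=0 .
\end{equation}
For $A=0$ it gives $\Gamma=0$. For $A>0$ the roots are positive and distinct,
since $c\ge2+A\sqrt{vv'}$, and their product is $vv'$. Positivity of
$\tau_{+-}$ and $\tau_{-+}$ requires $\Gamma<\sqrt{vv'}$. This selects the
smaller root, Eq.~(\ref{gamma}).

That expression is continuous for $K\ge0$ and $x,y\in[-1,1]$, and hence so is
$\psi$. The product law gives $\psi_K\ge Kxy$, and subadditivity of the entropy
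gives $\psi_K\le K$. Finally, if $Z_2$ is the normalization in Eq.~(\ref{tau}),
then $\psi_K+s(x)+s(y)=\ln Z_2-\eta x-\eta'y$. This is a Legendre transform,
whose Hessian is minus the inverse of the covariance matrix of the two spins.
Therefore
\begin{equation}
\partial_x\partial_y\psi_K=\frac{\Gamma}{vv'-\Gamma^2}\ge0 .
\end{equation}

\section{Bound on the number of loops}

Put $n=|U|$ and $\kappa=e(U)-n+1$. If $\kappa\le0$, Eq.~(\ref{loops}) is
trivial. If $\kappa=1$, then $U$ contains a loop, so $n\ge g\ge2r$ and the
inequality holds.

Let $\kappa\ge2$. The mean coordination number inside $U$ is $2+y$, with
$y=2(\kappa-1)/n$. Alon, Hoory and Linial \cite{AHL} proved that a graph with
mean coordination number $d\ge2$ and no loop shorter than $2r$ has at least
$2\sum_{l=0}^{r-1}(d-1)^l$ sites. Hence $n\ge2[(1+y)^r-1]/y$, which is the same
as $\kappa\ge(1+y)^r$. Since $r\ge4$, Bernoulli's inequality gives
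$\kappa^{1/4}-1\ge ry/4=r(\kappa-1)/(2n)$. It follows that
\begin{equation}
\frac{2n}{r}\ge\frac{\kappa-1}{\kappa^{1/4}-1}\ge\kappa^{3/4},
\end{equation}
which is Eq.~(\ref{loops}).

\section{Calculation of the local Gibbs state}

Fix $0<\delta<1$ and an integer $R\ge1$. The derivative of
$\sum_im_i(b+\alpha)$ with respect to $\alpha$ is $\sum_{i,k}\Cov(S_i,S_k)$, and
its integral over $[0,\delta]$ is at most $2N$. Hence there is
$\alpha_N\in[0,\delta]$ for which the Gibbs measure $\mu'$ with fields
$b+\alpha_N$ satisfies
\begin{equation}
\sum_{i,k}\Cov'(S_i,S_k)\le2N/\delta .
\label{susc}
\end{equation}

Let $y_{i,R}$ be the conditional mean of $S_i$ under $\mu'$, given the spins at
distance at least $R$ from $i$. Let $\zeta_i(R)$ be its variance. The function
$y_{i,R}$ depends only on the spins at distance exactly $R$, and its values lie
in $[-1,1]$. Thus $\sum_{d(i,k)=R}S_k-y_{i,R}$ is increasing. As in Newman's
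covariance inequality \cite{newman}, the FKG inequalities give
\begin{equation}
\zeta_i(R)=\Cov'(S_i,y_{i,R})\le\sum_{k:\,d(i,k)=R}\Cov'(S_i,S_k).
\end{equation}
The variance $\zeta_i(R)$ does not increase with $R$. Summing over the radii
$1,\dots,R$ and using Eq.~(\ref{susc}), we get
$\sum_i\zeta_i(R)\le2N/(\delta R)$. The non-negative numbers
$\varepsilon_i=\zeta_i(R)+m_i'-m_i$ therefore have the average
\begin{equation}
\bar\varepsilon\le\frac{2}{\delta R}+\Delta_N(\delta).
\end{equation}
This vanishes when we let $N\to\infty$, then $R\to\infty$, then $\delta\to0$.
All limits below are taken in this order.

Let $\Lambda=\Lambda_\ell(o)$ be the ball of radius $\ell$ around the random
site $o$. For $i\in\Lambda$ we have
$\Lambda_\ell(i)\subseteq\Lambda_{2\ell}(o)$. Counting the sites $o$ close to a
given $i$, we find for any $a,n>0$
\begin{equation}
\Pr\Big(\max_{i\in\Lambda}\varepsilon_i>a\Big)
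\le\Pr\big(|\Lambda_{2\ell}(o)|>n\big)+\frac{n\bar\varepsilon}{a}.
\end{equation}
The sizes of the balls are tight by condition (i). Hence
$\sum_{i\in\Lambda}\varepsilon_i\to0$ in probability.

With probability tending to one, $\Lambda_{R+\ell}(o)$ is a tree. In that case,
condition $\mu'$ on the spins at distance at least $R+\ell$ from $o$. The result
is an Ising model on a finite tree, hence a Markov chain whose bond laws have
the form (\ref{tau}). Its marginal on $\Lambda$ is thus exactly
$\nu_\Lambda[x]$, where the $x_i$ are the conditional magnetizations, and
$\mu'_\Lambda=\langle\nu_\Lambda[x]\rangle'$. The conditioned spins are at
distance at least $R$ from every $i\in\Lambda$, so
$\langle(x_i-m_i')^2\rangle'\le\zeta_i(R)$.

Both $|x_i|$ and $|m_i|$ are at most $\tanh(\gamma_i+1)$, and the marks in
$\Lambda$ are tight. The expression (\ref{nu}) is uniformly continuous on
compact sets of parameters. Therefore
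$\|\mu'_\Lambda-\nu_\Lambda[m]\|_{\rm TV}\to0$ in probability. Finally, the
monotone coupling of $\mu$ and $\mu'$ gives
$\|\mu_\Lambda-\mu'_\Lambda\|_{\rm TV}\le\frac12\sum_{i\in\Lambda}(m_i'-m_i)$.
The left side of Eq.~(\ref{TV}) does not depend on $R$ or $\delta$, so that
equation is proved.

\section{Calculation of $\Phi$ for a self-consistent law}

Let $\rho$ be self-consistent and let $\Lambda$ be a finite subtree of the Bethe
lattice. Draw the disorder on its sites and on the bonds touching it.
Independently, put independent fields of law $\rho$ on the directed bonds
entering it. Equation (\ref{cav}) then determines both cavity fields on every
bond touching $\Lambda$. By Eq.~(\ref{rde}), their joint law with the disorder
does not change when a site is added to $\Lambda$. Kolmogorov's extension
theorem gives a solution of Eq.~(\ref{cav}) on the whole lattice, with a law
invariant under all automorphisms. Hence
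$x_i=\tanh[b_i+\sum_k\theta(K_{ik},\eta_{k\to i})]$ is an invariant profile.

Put $P_{i\to j}(\sigma)=e^{\eta_{i\to j}\sigma}/(2\cosh\eta_{i\to j})$ and
consider the normalized laws
\begin{equation}
\frac{1}{Z_o}e^{b_oS_o}\prod_{j\sim o}e^{K_{oj}S_oS_j}P_{j\to o}(S_j),\qquad
\tau_{oj}=\frac{1}{Z_{oj}}e^{K_{oj}S_oS_j}P_{o\to j}(S_o)P_{j\to o}(S_j).
\end{equation}
Then $\mathcal P(\rho)=\E[\ln Z_o-\frac12\sum_j\ln Z_{oj}]$. By
Eq.~(\ref{cav}), $\tau_{oj}$ is a marginal of the first law and has means
$x_o,x_j$. It is therefore the maximizer in Eq.~(\ref{psi}). In the first law
the neighbors are independent given $S_o$. Averaging the logarithm of each law
with respect to itself, we get
\begin{align}
\ln Z_o&=b_ox_o+s(x_o)+\sum_j\big[K_{oj}\langle S_oS_j\rangle+H(\tau_{oj})
-s(x_o)+\langle\ln P_{j\to o}\rangle\big],\\
\ln Z_{oj}&=K_{oj}\langle S_oS_j\rangle+H(\tau_{oj})
+\langle\ln P_{o\to j}\rangle+\langle\ln P_{j\to o}\rangle .
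\end{align}
Thus $\ln Z_o-\frac12\sum_j\ln Z_{oj}$ equals the integrand of Eq.~(\ref{Phi})
plus
\begin{equation}
\frac12\sum_{j\sim o}\big[s(x_j)-s(x_o)+\langle\ln P_{j\to o}\rangle
-\langle\ln P_{o\to j}\rangle\big].
\end{equation}
The summand is antisymmetric in $o$ and $j$. It is integrable because
$\E|\eta|\le\E|b|+(z-1)\E K$. Its mean vanishes by Eq.~(\ref{mtp}), and so
$\Phi[x]=\mathcal P(\rho)$.

\section{Independence of the branches}

Assume the setting of Section VII\,A, at a regular point. Let $\omega$ denote
the disorder on the Bethe lattice and $\nu^\omega$ the limiting state. Fix a
directed bond $i\to j$. Choose one field or coupling outside the branch of $i$,
possibly $K_{ij}$ itself, and obtain $\omega'$ by resampling it. Let $\Lambda$
be a ball containing $i$, $j$ and the sites on which that variable acts. Let
$\Xi(S)$ be the resulting change of $-\beta\mathcal H$.

We perform the same operation on $G_N$. To do so we identify a ball around a
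random site with a ball of the Bethe lattice, by a uniformly chosen isomorphism.
Its radius tends to infinity so slowly that this is possible with probability
tending to one. On $G_N$ we have exactly
$\mu_\Lambda^{\omega'}\propto e^{\Xi}\mu_\Lambda^{\omega}$. The disorders
$\omega$ and $\omega'$ have the same law. By Section VI, each of the pairs
$(\omega,\mu^\omega_\Lambda)$ and $(\omega',\mu^{\omega'}_\Lambda)$ converges in
law to $(\omega,\nu^\omega_\Lambda)$. In any joint subsequential limit, the two
measures are therefore $\nu^\omega_\Lambda$ and $\nu^{\omega'}_\Lambda$, and
\begin{equation}
\nu_\Lambda^{\omega'}\propto e^{\Xi}\,\nu_\Lambda^{\omega}
\quad\text{almost surely}.
\label{tilt}
\end{equation}

By the Markov property, the law of $S_i$ given all spins of $\Lambda$ on the
side of $j$ is proportional to $\exp[S_i(\eta_{i\to j}+K_{ij}S_j)]$. The factor
$e^{\Xi}$ either depends only on those spins or replaces $K_{ij}$ by its new
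value. In both cases Eq.~(\ref{tilt}) gives
$\eta_{i\to j}(\omega')=\eta_{i\to j}(\omega)$. By iteration,
$F=\tanh\eta_{i\to j}$ is almost surely unchanged when finitely many variables
outside the branch are resampled.

Now let $\omega''$ be obtained by resampling all of them. For $\epsilon>0$,
choose a function $F_0$ of finitely many variables with $\E|F-F_0|<\epsilon$.
Let $\tilde\omega$ agree with $\omega''$ on those variables and with $\omega$
elsewhere. Then $F(\tilde\omega)=F(\omega)$ and
$F_0(\tilde\omega)=F_0(\omega'')$, so $\E|F(\omega'')-F(\omega)|\le2\epsilon$.
Since $\epsilon$ is arbitrary, $\eta_{i\to j}$ is almost surely a function of
the disorder in the branch of $i$ alone.

\end{document}
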